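# The two-dimensional nonlinear stochastic heat equation: pointwise limits beyond the $L^2$-subcritical regime

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the stochastic heat equation on $\mathbb R^2$ with noise correlated on spatial scale $\sqrt\rho$ and of strength $\sqrt{4\pi/\log(1/\rho)}\,\sigma(u)$. Its pointwise limit as $\rho\downarrow0$ is known when $\sigma$ is *$L^2$-subcritical*, which means that $\sigma$ and all its renormalisations are Lipschitz.

For scalar equations we remove this hypothesis. If the slope of $\sigma$ at infinity is below $1$, then the block averages on successive space-time scales converge to a diffusion. The function $\sigma$ need only be continuous. Two new regimes appear. If the slope of $\sigma$ at a zero exceeds $1$, then the limit law has an atom at that zero (*partial extinction*). For nonnegative solutions, if the slope at infinity exceeds $1$, then the solution tends to zero in probability (*extinction*). For concave $\sigma$ with $\sigma(0)=0$ this gives the full phase diagram off the critical lines.

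The proofs carry over to the plane the interaction chain and the moment relations used to renormalise interacting diffusions on the hierarchical group.

## 1 Background, goals and outline

### 1.1 Background

**Linear noise.** In two dimensions the heat equation with multiplicative space-time white noise is scale critical. To obtain a limit, the noise is smoothed and damped logarithmically [BC98]. For $\sigma(u)=\beta u$, Caravenna, Sun and Zygouras [CSZ17] showed that the solution at a point has a log-normal limit when $\beta<1$, and tends to zero when $\beta\ge1$. (All thresholds are quoted in the normalisation of (2.1) below.)

**Nonlinear noise.** Dunlap and Gu [DGu22] treated Lipschitz $\sigma$ with $\sigma(0)=0$ and Lipschitz constant below $1$. They identified the limit through a forward-backward stochastic differential equation, whose squared diffusion coefficient follows the flow
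$$\partial_\theta H=\tfrac12HH'',\qquad H(0,\cdot)=\sigma^2. \tag{1.1}$$
Dunlap and Graham [DGr23a] extended this to all Lipschitz $\sigma$ for which $\sqrt{H(\theta,\cdot)}$ stays Lipschitz up to $\theta=1$, and called such $\sigma$ $L^2$-subcritical. Sufficient conditions are given in [DGr23b].

The hypothesis excludes the branching coefficient $\sqrt u$ and the Fisher-Wright coefficient $\sqrt{u(1-u)}$. It also excludes smooth bounded coefficients such as $\beta\tanh u$ once $\beta>1$ (see Theorem 3.2). To our knowledge, the limit for nonlinear $\sigma$ beyond the $L^2$-subcritical regime has remained open.

**Interacting diffusions.** Greven, den Hollander and Oomen [GHO21], building on [DG93] and [BCGH95], renormalise populations with seed-bank on the hierarchical group. The block averages around a site form a martingale in the scale, called the *interaction chain*. A *moment relation* equates the variance of this chain to the number of scales, suitably weighted, times the renormalised diffusion function. This relation yields clustering and universality without any smallness of the noise. It is the idea we use. A rescaled form of (1.1) also occurs in this literature [FS06].

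### 1.2 Goals

The paper has three goals:

1. We identify the pointwise limit for every continuous $\sigma$ with slope below $1$ at infinity. The linear case shows that the constant $1$ cannot be improved.
2. We show that the limit charges a zero of $\sigma$ at which the slope exceeds $1$.
3. We show that nonnegative solutions die out locally when the slope at infinity exceeds $1$.

**Remark 1.1 [What is not covered].** We do not treat slope exactly $1$ at infinity, slopes that oscillate across $1$, or supercritical growth for solutions unbounded in both directions. The solution must stay between consecutive zeros of $\sigma$. Within the $L^2$-subcritical regime, [DGr23a] also covers systems and more general initial states. ■

### 1.3 Outline

- **Part I: Model and main results.** Section 2 defines the model and the limiting diffusion. Section 3 states the theorems.
- **Part II: Preparations and proofs.** Section 4 shows that the interaction chain is insensitive to small shifts of its base point. Section 5 analyses (1.1). Sections 6–8 prove the theorems.

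# PART I. MODEL AND MAIN RESULTS

## 2 Introduction of model and basic properties

### 2.1 Model

**Noise.** Let $p_r(x)=(2\pi r)^{-1}e^{-|x|^2/2r}$, and let $P_r$ denote convolution with $p_r$. Let $R$ be a bounded, continuous, symmetric, positive definite probability density on $\mathbb R^2$. For $\rho\in(0,1)$ put
$$L=\log(1/\rho),\qquad R_\rho(x)=\rho^{-1}R(x/\sqrt\rho).$$
Let $W^\rho$ be a Wiener process with $\mathbb E[W^\rho_s(x)W^\rho_t(x')]=(s\wedge t)R_\rho(x-x')$.

**Diffusion function.** Let $I\subset\mathbb R$ be a closed interval with nonempty interior $I^\circ$. Let $\sigma\colon I\to[0,\infty)$ be continuous, positive on $I^\circ$, zero at the finite endpoints of $I$, and of at most linear growth. Write $g=\sigma^2$.

**Evolution equation.** For a bounded measurable $u_0\colon\mathbb R^2\to I$, consider
$$\mathrm du_t=\tfrac12\Delta u_t\,\mathrm dt+\sqrt{4\pi/L}\;\sigma(u_t)\,\mathrm dW^\rho_t. \tag{2.1}$$
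A *solution* is an $I$-valued predictable mild solution, on some space with filtration $(\mathcal F_t)$, such that $\sup_{t\le T,\,x}\mathbb E|u_t(x)|^p<\infty$ for all $T$ and $p$. Our results hold for any family of solutions indexed by $\rho$. Uniqueness is not used.

For Lipschitz $\sigma$, the usual solution stays in $I$ by the comparison principle [CH19]. In particular, any Lipschitz function on $\mathbb R$ with a constant initial state fits the setting. If $\sigma(u_0)\neq0$, take for $I$ the closure of the component of $\{\sigma\ne0\}$ containing $u_0$, and change the sign of the noise if needed.

We distinguish two regimes:

- **(Sub)** $I$ is bounded, or $\limsup_{y\in I,\,|y|\to\infty}\sigma(y)/|y|<1$.
- **(Sup)** $I=[0,\infty)$ and $\liminf_{y\to\infty}\sigma(y)/y>1$.

### 2.2 Block averages

For $z=(t,x)$ write $u(z)=u_t(x)$. The process
$$N^z_s=P_{t-s}u_s(x),\qquad s\in[0,t],$$
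is a continuous martingale that runs from $P_tu_0(x)$ to $u(z)$. The *interaction chain* at $z$ is
$$M^z(q)=N^z_{(t-\rho^q)\vee0},\qquad q\in[0,1].$$
Thus $M^z(q)$ is a block average on spatial scale $\rho^{q/2}$, taken a time $\rho^q$ before $t$.

### 2.3 Renormalised diffusion function

Primes denote derivatives in the state variable $y$.

**Proposition 2.1 [Well-posedness of the limit].** *Assume (Sub).*

*(a) There is exactly one continuous function $H$ on $[0,1]\times I$ that is positive and $C^{1,2}$ on $(0,1]\times I^\circ$, solves (1.1), vanishes at the finite endpoints of $I$, and satisfies $H(\theta,y)\le C(1+y^2)$.*

*(b) For every starting time in $[0,1)$ and starting point in $I$, the equation*
$$\mathrm d\Gamma(q)=\sqrt{H(1-q,\Gamma(q))}\,\mathrm dB(q),\qquad q\le1, \tag{2.2}$$
*with $B$ a Brownian motion, has a pathwise unique $I$-valued strong solution. The process $H(1-q,\Gamma(q))$ is a martingale with terminal value $g(\Gamma(1))$.*

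## 3 Main results

Fix $t>0$ and $x\in\mathbb R^2$, and put $y_0=P_tu_0(x)$. Under (Sub), let $\Gamma$ solve (2.2) with $\Gamma(0)=y_0$. All limits are taken as $\rho\downarrow0$.

### 3.1 Multi-scale limit

**Theorem 3.1 [Multi-scale limit].** *Assume (Sub).*

*(a) The chain $M^{(t,x)}$ converges in law to $\Gamma$ in $C([0,1])$, and $u_t(x)$ converges in law to $\Gamma(1)$.*

*(b) Let $x_1^\rho,\dots,x_n^\rho\to x$ be such that $1\wedge(\log|x_i^\rho-x_j^\rho|^2/\log\rho)\to q_{ij}$. Then the chains at the points $(t,x_i^\rho)$ converge jointly to solutions $\Gamma_1,\dots,\Gamma_n$ of (2.2) started at $y_0$. These are driven by the components of a Brownian vector with $\mathrm d\langle B_i,B_j\rangle=1_{\{q<q_{ij}\}}\mathrm dq$. The values $u_t(x_i^\rho)$ converge jointly to the $\Gamma_i(1)$.*

For $\sigma(y)=\beta\sqrt y$ we get $H=\beta^2y$, so $\Gamma$ is a Feller branching diffusion. For $\sigma(y)=\beta\sqrt{y(1-y)}$ we get $H=y(1-y)/(\beta^{-2}+\theta)$, so $\Gamma(1)$ is a standard Fisher-Wright diffusion at time $\log(1+\beta^2)$. Both hold for all $\beta>0$.

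### 3.2 Partial extinction

**Theorem 3.2 [Atom at a zero].** *Assume (Sub), that $I$ has left endpoint $0$, and that $y_0\in I^\circ$.*

*(a) If $\sup_{y\in I^\circ}\sigma(y)/y<1$, then $\Gamma(1)>0$ a.s.*

*(b) If $\liminf_{y\downarrow0}\sigma(y)/y>1$, then $0<\mathbb P(\Gamma(1)=0)<1$. Moreover, there are $c,\eta>0$ and $\theta_1<1$ such that $H(\theta,y)\ge cy^{2-\eta}$ for all $\theta\in[\theta_1,1]$ and all small $y$.*

The last bound shows that $\sqrt H$ is not Lipschitz. Hence every $\sigma$ in part (b) lies outside the $L^2$-subcritical regime.

### 3.3 Extinction

**Theorem 3.3 [Extinction].** *Assume (Sup). Then $u_t(x)\to0$ in probability.*

The conclusion holds however small $\sigma$ is on a bounded set. The three theorems combine as follows.

**Corollary 3.4 [Phase diagram].** *Let $I=[0,\infty)$, let $\sigma$ be concave, and let $y_0>0$. Let $\beta_0\ge\beta_\infty$ be the limits of $\sigma(y)/y$ at $0$ and at $\infty$.*

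1. *If $\beta_0<1$, then the limit law of $u_t(x)$ has mean $y_0$ and no atom at $0$.*
2. *If $\beta_\infty<1<\beta_0$, then the limit law has mean $y_0$ and an atom at $0$.*
3. *If $\beta_\infty>1$, then the limit law is $\delta_0$.*

### 3.4 Heuristics behind the multi-scale limit

At scale $q$, the quadratic variation of the chain grows at a rate that is a spatial average of $g(u)$. Seen from larger scales, all points in this average are interchangeable with the base point. So we expect a limit $M$ to satisfy
$$\mathrm d\langle M\rangle(q)=\mathbb E[g(M(1))\mid\text{past up to }q]\,\mathrm dq.$$
This is the forward-backward structure of [DGu22]. We obtain it by averaging over the base point, in the spirit of [GPV88], rather than by comparing two solutions of (2.1). For this reason no Lipschitz bound enters. The moment relation then controls the chain near the endpoints of $I$, where (1.1) degenerates.

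# PART II. PREPARATIONS AND PROOFS

## 4 Preparation: estimates for the interaction chain

Throughout this section (Sub) or (Sup) holds, and $\rho$ is small. Time coordinates of base points lie in a fixed interval $[t_0,T]$ with $t_0>0$. Constants and limits are uniform in the base points.

### 4.1 Quadratic variation and moments

For $r>0$ and $A\in(0,\infty]$ define
$$\lambda^{r,A}_s(w)=\int e^{-|k|^2/4r}R_\rho(k)\,\Big[\sigma\big(u_s(w+\tfrac k2)\big)\,\sigma\big(u_s(w-\tfrac k2)\big)\wedge A\Big]\,\mathrm dk.$$
Write $\lambda^r=\lambda^{r,\infty}$, and $\lambda^{r,A}(z)=\lambda^{r,A}_t(x)$. These quantities increase with $r$ and with $A$.

The identity $p_r(w+\frac k2)p_r(w-\frac k2)=p_{r/2}(w)p_{2r}(k)$ gives
$$\mathrm d\langle N^z\rangle_s=\frac1{Lr}\,P_{r/2}\lambda^r_s(x)\,\mathrm ds,\qquad r=t-s. \tag{4.1}$$
Let $\xi$ be a standard normal vector independent of everything else, and put $\zeta_v=(-\rho^v,(\rho^v/2)^{1/2}\xi)$. Then, for $\rho^v\le t$,
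$$\mathrm d\langle M^z\rangle(v)=\alpha^z(v)\,\mathrm dv,\qquad \alpha^z(v)=\mathbb E_\xi\big[\lambda^{\rho^v}(z+\zeta_v)\big]. \tag{4.2}$$

**Lemma 4.1 [Moments].** *Under (Sub) there is a $p>2$ such that $\sup_{s\le T,\,w}\|u_s(w)\|_p\le C$ and $\|\lambda^r(z)\|_{p/2}\le C$. Moreover,*
$$\|M^z(q)-M^z(q')\|_p^2\le C|q-q'|,\qquad \|M^z(0)-P_tu_0(x)\|_p^2\le C/L.$$

*Proof.* Let $X$ be a continuous martingale with $\mathrm d\langle X\rangle=h_s\,\mathrm ds$. The inequalities of Itô and Hölder give
$$\|X_t\|_p^2\le\|X_0\|_p^2+(p-1)\int_0^t\|h_s\|_{p/2}\,\mathrm ds.$$
Choose $\beta<1$ with $\sigma(y)\le\beta|y|+C$, and $p>2$ with $(p-1)\beta^2<1$. Put $m=\sup_{s\le T,w}\|u_s(w)\|_p$, which is finite. By Minkowski's inequality,
$$\|\lambda^r_s(w)\|_{p/2}\le(\beta m+C)^2\min(1,Cr/\rho). \tag{4.3}$$
Hence (4.1) gives $m^2\le\|u_0\|_\infty^2+(p-1)(1+C/L)(\beta m+C)^2$, and so $m$ is bounded. The remaining claims follow from the same inequality applied to increments. □

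**Lemma 4.2 [Microscopic regularity].** *We have $\sup_{s\le T,w}\mathbb E|u_s(w)|\le C$ and $\mathbb E|u(z)-M^z(1)|\to0$. For $v<1$ and $A<\infty$, uniformly in $r\ge\rho^v$,*
$$\mathbb E\big|\lambda^{r,A}(z)-g(M^z(1))\wedge A\big|\to0. \tag{4.4}$$
*Under (Sub), (4.4) also holds for $A=\infty$.*

*Proof.* Under (Sub) the first bound follows from Lemma 4.1. Under (Sup) it follows from $u\ge0$ and $\mathbb Eu_s=P_su_0$. We claim that, for fixed $b\geq1$ and small $\rho$,
$$\mathbb E|u(z)-N^z_{t-b\rho}|\le C\sqrt{b/L}. \tag{4.5}$$
Under (Sub) this follows from (4.1) and (4.3). Under (Sup), put $X=1+N^z$. Since $R_\rho\le C/\rho$ and $\sigma(u)\le C(1+u)$, we have $\mathrm d\langle X\rangle\le C(L\rho)^{-1}X^2\,\mathrm ds$. Therefore
$$\mathbb E[(X_t-X_{t-b\rho})^2\mid\mathcal F_{t-b\rho}]\le(e^{Cb/L}-1)X_{t-b\rho}^2.$$
Taking square roots and then expectations gives (4.5). The choice $b=1$ proves the second claim.

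Two translates of $p_{b\rho}$ by $x$ and $x'$ are at $L^1$-distance at most $C|x-x'|/\sqrt{b\rho}$. Thus
$$\mathbb E|u_t(x)-u_t(x')|\le C\sqrt{b/L}+C|x-x'|/\sqr t{b\rho}$$
holds, where the last denominator is $\sqrt{b\rho}$. Letting $\rho\downarrow0$ and then $b\to\infty$, we see that the left-hand side tends to zero when $|x-x'|=O(\sqrt\rho)$.

Now substitute $k=\sqrt\rho\,k'$ in $\lambda^{r,A}$. Since $\sigma$ is continuous, $u$ is tight and $\rho/r\to0$, dominated convergence gives (4.4). Under (Sub), Lemma 4.1 provides the uniform integrability needed for $A=\infty$. □

### 4.2 Shifting the base point

**Lemma 4.3 [Nearby points].** *Let $0<q<v\le1$ and $|t-t'|+|x-x'|^2=O(\rho^v)$. Define $\tilde q$ by $t'-\rho^{\tilde q}=t-\rho^q$. Then $\tilde q\to q$ and $\mathbb E|M^z(q)-M^{z'}(\tilde q)|\to0$. Under (Sub), $\mathbb E|M^z(q)-M^{z'}(q)|\to0$ for all $q\in[0,v]$.*

*Proof.* Both $M^z(q)$ and $M^{z'}(\tilde q)$ are integrals of $u_{t-\rho^q}$ against heat kernels. The $L^1$-distance between these kernels tends to zero, and $\mathbb E|u|\le C$. The last claim follows from the equicontinuity in Lemma 4.1. □

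A *window of scale $q_*\in(0,1)$* around $z$ is a random point
$$\mathbf z=(\mathbf t,\mathbf x)=z+(r\xi_0,\sqrt r\,\xi_1),\qquad r=\rho^{q_0},\quad q_0=q_0(\rho)\to q_*,$$
independent of the solution. Here $(\xi_0,\xi_1)\in[-3,0]\times\mathbb R^2$ has a density that does not depend on $\rho$. Translations are continuous in $L^1$. Hence, for $v>q_*$, the total variation distance between the laws of $\mathbf z$ and $\mathbf z+\zeta_v$ tends to zero.

**Lemma 4.4 [Shift lemma].** *Let $\mathbf z$ be a window of scale $q_*$, and let $q_*<v_1,\dots,v_n<v<1$. Let $(\Theta^z)$ be a random field, independent of $(\mathbf z,\xi)$ and bounded by $1$, such that:*

*(i) $\Theta^{\mathbf z+\zeta_v}-\Theta^{\mathbf z}\to0$ in probability;*

*(ii) $\lim_{\delta\downarrow0}\limsup_{\rho\downarrow0}\mathbb E\big[|\Theta^{\mathbf z}|\,(1\wedge\operatorname{osc}_{[v_i-\delta,v_i+\delta]}M^{\mathbf z})\big]=0$ for each $i$.*

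*Put $F^z=\Theta^zf(M^z(v_1),\dots,M^z(v_n))$, with $f$ bounded and uniformly continuous. Then, for $A<\infty$,*
$$\mathbb E\big[F^{\mathbf z}\lambda^{\rho^v,A}(\mathbf z+\zeta_v)\big]-\mathbb E\big[F^{\mathbf z}\,\big(g(M^{\mathbf z}(1))\wedge A\big)\big]\to0.$$
*Under (Sub) this also holds for $A=\infty$.*

*Proof.* Write $\mathbf z'=\mathbf z+\zeta_v$. By Lemma 4.3, $M^{\mathbf z}(v_i)-M^{\mathbf z'}(\tilde v_i)\to0$ in probability, where $\tilde v_i\to v_i$. Property (ii) transfers from $\mathbf z$ to $\mathbf z'$, because their laws are close in total variation. Together with (i), this gives $F^{\mathbf z}-F^{\mathbf z'}\to0$ in probability.

The variable $\lambda^{\rho^v,A}(\mathbf z')$ is bounded, or bounded in $L^{p/2}$. Therefore
$$\mathbb E[F^{\mathbf z}\lambda^{\rho^v,A}(\mathbf z')]=\mathbb E[F^{\mathbf z'}\lambda^{\rho^v,A}(\mathbf z')]+o(1)=\mathbb E[F^{\mathbf z}\lambda^{\rho^v,A}(\mathbf z)]+o(1).$$
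The second equality uses total variation again. Now apply (4.4). □

## 5 Preparation: the renormalisation flow

Assume (Sub). Fix $\beta\in(0,1)$ such that $g(y)-\beta^2y^2\to-\infty$ along the infinite ends of $I$. Define
$$\psi(y)=\inf\{Q(y)\colon Q\text{ a quadratic polynomial},\ Q''=2\beta^2,\ Q\ge g\text{ on }I\}.$$
Then $\psi-\beta^2y^2$ is the concave envelope of $g-\beta^2y^2$. Consequently $\psi$ is continuous, $g\le\psi\le C(1+y^2)$, and $\psi$ vanishes at the finite endpoints of $I$.

### 5.1 Moment relation

**Definition 5.1 [Self-consistent martingale].** Let $M$ be a continuous, square-integrable, $I$-valued martingale on $[q_0,1]$, in a filtration $(\mathcal G_q)$ satisfying the usual conditions. Let $a$ be the càdlàg version of $a(q)=\mathbb E[g(M(1))\mid\mathcal G_q]$. We call $M$ *self-consistent* if $\mathrm d\langle M\rangle=a(q)\,\mathrm dq$. ■

Since $a$ is a martingale, a self-consistent $M$ satisfies the *moment relation*
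$$\mathbb E[M(1)^2\mid\mathcal G_q]=M(q)^2+(1-q)\,a(q). \tag{5.1}$$

**Lemma 5.2 [A priori bounds].** *Let $M$ be self-consistent, and let $Q$ be a quadratic polynomial with $Q''=2c<2$. If $Q\ge g$ on $I$, then a.s., for all $q$,*
$$a(q)\le\frac{Q(M(q))}{1-c(1-q)}.$$
*If $Q\le g$ on $I$, then the reverse inequality holds. In particular, $a(q)\le\psi(M(q))/(1-\beta^2(1-q))$. Moreover, for each compact $J\subset I^\circ$ there is an $m_J>0$, depending only on $g$ and $J$, such that $a(q)\ge m_J$ whenever $M(q)\in J$.*

*Proof.* By (5.1), $\mathbb E[Q(M(1))\mid\mathcal G_q]=Q(M(q))+c(1-q)a(q)$. This gives both inequalities. For the last claim, use $Q(y)=\frac12g(y_*)+c(y-y_*)^2$ with $y_*\in J$ and $c$ very negative, and cover $J$ by finitely many intervals on which such a $Q$ is bounded away from zero. □

### 5.2 Proof of Proposition 2.1

We use two standard facts about the equation $\partial_\theta G=\frac12GG''$ ([LSU68], [KS80]).

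- **(P1)** Let $J$ be a compact interval. Suppose that the initial and lateral data are smooth, strictly positive, and compatible to first order at the corners. Then there is a solution in $C^{1,2}([0,1]\times J)$, with values between the extremes of the data.
- **(P2)** A sequence of solutions that is locally bounded, and locally bounded away from zero, is precompact in $C^{1,2}_{\rm loc}((0,1]\times I^\circ)$.

**Step 1: Uniqueness.** We integrate in time, as in Oleinik's argument for the porous medium equation (see [V07]). Let $H_1,H_2$ be two solutions, and put $E(\theta,y)=\int_0^\theta(H_1-H_2)(s,y)\,\mathrm ds$. Since $\partial_\theta\log H_i=\frac12H_i''$ and the initial values agree, we have $E''=2\log(H_1/H_2)$ on $I^\circ$. Hence
$$\partial_\theta E=\kappa E'',\qquad 0<\kappa\le\tfrac12\max(H_1,H_2)\le C(1+y^2),$$
where $2\kappa$ is the logarithmic mean of $H_1$ and $H_2$.

The function $E$ is continuous and grows at most quadratically. It vanishes at $\theta=0$ and at the finite endpoints of $I$. For every $\varepsilon>0$, the function $\varepsilon e^{13C\theta}(1+y^2)^2$ is a strict supersolution of this linear equation. The maximum principle shows that it dominates $|E|$. Thus $E=0$ and $H_1=H_2$.

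**Step 2: Existence.** Let $J_n$ be compact intervals with $J_n\subset J_{n+1}^\circ$ and union $I^\circ$. Choose smooth positive functions $g_n^\pm$ on $J_n$ such that
$$g_n^-\le g\le g_n^+\le\psi+2/n\ \text{ on }J_n,\qquad |g_n^\pm-g|\le2/n\ \text{ on }J_{n-1}.$$
At both endpoints $y$ of $J_n$ we require in addition that
$$g_n^-(y)\le m_{J_n},\quad (g_n^-)''(y)=0,\qquad g_n^+(y)=\psi(y)+1/n,\quad (g_n^+)''(y)=2\beta^2.$$
Let $G_n^\pm$ be the solutions from (P1) with initial values $g_n^\pm$ and lateral values
$$G_n^-(\theta,y)=g_n^-(y),\qquad G_n^+(\theta,y)=g_n^+(y)/(1-\beta^2\theta).$$

For a quadratic $Q$ with $Q''=2c$, the function $\hat Q=Q/(1-c\theta)$ solves the equation while $c\theta<1$. For a solution $G$, the difference $D=G-\hat Q$ satisfies $\partial_\theta D=\frac12GD''+\frac12\hat Q''D$. So the maximum principle lets us compare $G$ with $\hat Q$. This gives
$$G_n^\pm\le(\psi+2/n)/(1-\beta^2\theta). \tag{5.2}$$

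Next fix $y_*\in I^\circ$ and a small $\varepsilon>0$. For large $c$ and $n$, we make two comparisons.

- Compare $G_n^\pm$ from below with the solution started from $g(y_*)-\varepsilon-c(y-y_*)^2$, on the interval where that function is positive.
- Compare $G_n^\pm$ from above with the solution started from $g(y_*)+\varepsilon+c(y-y_*)^2$, on a small interval around $y_*$ and for $\theta\le1/2c$. The lateral inequality holds by (5.2).

The first comparison gives locally uniform positive lower bounds. By (P2), along a subsequence $G_n^\pm$ converge to solutions $H^\pm$. The two comparisons show that $H^\pm$ attain the initial value $g$ continuously. By (5.2) they grow at most quadratically and vanish continuously at the finite endpoints. This proves (a). By Step 1, $H^+=H^-=H$.

**Step 3: The diffusion.** The function $\sqrt H$ is locally Lipschitz on $(0,1]\times I^\circ$ and has linear growth. So (2.2) has a unique strong solution for $q<1$, up to the hitting time of an endpoint of $I$. An $I$-valued local martingale must stay at an endpoint once it gets there, and staying there solves (2.2). Linear growth gives $\mathbb E\sup\Gamma^2<\infty$, so $\Gamma$ extends continuously to $q=1$.

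By Itô's formula and (1.1), $H(1-q,\Gamma(q))$ is a martingale when stopped on leaving a compact subset of $[0,1)\times I^\circ$. It is continuous and dominated by $C(1+\sup\Gamma^2)$. Hence it is a martingale up to $q=1$. □

In particular, solutions of (2.2) are self-consistent.

### 5.3 Identification of self-consistent martingales

The following converse adapts the decoupling argument of [MPY94] to the barriers $G_n^\pm$.

**Proposition 5.3 [Identification].** *If $M$ is self-consistent, then $a(q)=H(1-q,M(q))$ a.s. for each $q$.*

*Proof.* If $q=1$, or $M(q)$ is an endpoint of $I$, then the claim is immediate. So let $q<1$, work on the event $\{M(q)\in J_n\}$, and let $G=G_n^\pm$. Let $\tau$ be the first time after $q$ at which $M$ hits $\partial J_n$, capped at $1$. Put $\delta(v)=a(v)-G(1-v,M(v))$. On $[q,\tau]$, Itô's formula gives
$$\mathrm d\delta=\mathrm da-G'\,\mathrm dM-\tfrac12G''\delta\,\mathrm dv.$$
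Since $G'$ and $G''$ are bounded,
$$\delta(q)=\mathbb E\Big[\delta(\tau)\exp\Big(\tfrac12\int_q^\tau G''(1-v,M(v))\,\mathrm dv\Big)\,\Big|\,\mathcal G_q\Big].$$
By Lemma 5.2, the identity $a(1)=g(M(1))$ and the choice of the data, we have $\delta(\tau)\le0$ for $G_n^+$ and $\delta(\tau)\ge0$ for $G_n^-$. Hence
$$G_n^-(1-q,M(q))\le a(q)\le G_n^+(1-q,M(q)).$$
Let $n\to\infty$ along the subsequence of Step 2. □

## 6 Proofs: multi-scale limit

Assume (Sub). Let $z=(t,x^\rho)$, and define the locally averaged rate
$$\bar\alpha^z(q)=L\int_q^{q+1/L}\alpha^z(v)\,\mathrm dv.$$

**Lemma 6.1 [Local equilibrium].** *Let $0<q_1<q<1$, and let $\Phi_\rho$ be $\mathcal F_{t-\rho^{q_1}}$-measurable with $|\Phi_\rho|\le1$. Then*
$$\mathbb E\big[\Phi_\rho\big(\bar\alpha^z(q)-H(1-q,M^z(q))\big)\big]\to0.$$

*Proof.* Let $\mathbf q$ be uniform on $[q,q+1/L]$, and let $\mathbf z$ be $z$ plus an independent copy of $\zeta_{\mathbf q}$. Since $\rho^{\mathbf q}=\rho^qe^{-U}$ with $U$ uniform on $[0,1]$, the point $\mathbf z$ is a window of scale $q$. By (4.2) and (4.4),
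$$\mathbb E[\Phi_\rho\bar\alpha^z(q)]=\mathbb E[\Phi_\rho\,g(M^{\mathbf z}(1))]+o(1). \tag{6.1}$$

By Lemma 4.1 and Kolmogorov's criterion, $(\Phi_\rho,M^{\mathbf z}|_{[q,1]})$ is tight, and the squares of the chain are uniformly integrable. Let $(\Phi,M)$ be a subsequential limit. We have $\mathbf t-\rho^q\ge t-\rho^{q_1}$ for small $\rho$, so $\Phi_\rho$ is known when the chain $M^{\mathbf z}|_{[q,1]}$ starts. Hence $M$ is a martingale in the filtration generated by $\Phi$ and $M$.

Let $q<v_1,\dots,v_n\le q'<q''\le1$. Let $h$ and $f$ be Lipschitz and bounded by $1$, and put
$$F^z=h(\Phi_\rho)f(M^z(v_1),\dots,M^z(v_n)).$$
By (4.2),
$$\mathbb E\big[F^{\mathbf z}\big(M^{\mathbf z}(q'')^2-M^{\mathbf z}(q')^2\big)\big]=\int_{q'}^{q''}\mathbb E\big[F^{\mathbf z}\lambda^{\rho^v}(\mathbf z+\zeta_v)\big]\,\mathrm dv.$$
Apply Lemma 4.4 with $\Theta^z=h(\Phi_\rho)$ and $A=\infty$. Condition (i) is trivial, and (ii) follows from Lemma 4.1 and Doob's inequality. In the limit we obtain
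$$\mathbb E\big[F\,(M(q'')^2-M(q')^2)\big]=(q''-q')\,\mathbb E[F\,g(M(1))].$$
This says that $M^2-\int a\,\mathrm dv$ is a martingale. By continuity of $M$, the property persists in the augmented right-continuous filtration. So $M$ is self-consistent, and Proposition 5.3 gives
$$\mathbb E[\Phi\,g(M(1))]=\mathbb E[\Phi\,H(1-q,M(q))].$$
Finally, $M^{\mathbf z}(q)-M^z(q)\to0$ in probability by Lemma 4.3. Combining this with (6.1) proves the claim along the subsequence. Since the subsequence was arbitrary, the lemma follows. □

**Proof of Theorem 3.1.** The chains are tight and start from $y_0+o(1)$, by Lemma 4.1. Let $0<q_1<q_2<1$ and let $\Phi_\rho$ be as in Lemma 6.1. Replacing $\alpha^z$ by $\bar\alpha^z$ in an integral over $[q_1,q_2]$ costs $O(1/L)$ in expectation. So Lemma 6.1 and bounded convergence give
$$\mathbb E\Big[\Phi_\rho\Big(M^z(q_2)^2-M^z(q_1)^2-\int_{q_1}^{q_2}H(1-q,M^z(q))\,\mathrm dq\Big)\Big]\to0. \tag{6.2}$$
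Thus every limit point is an $I$-valued continuous martingale with quadratic variation $\int H(1-q,M(q))\,\mathrm dq$. It is therefore a weak solution of (2.2), and has the law of $\Gamma$ by Proposition 2.1. By Lemma 4.2, $u(z)-M^z(1)\to0$ in probability. This proves (a).

For (b), all the chains are martingales in the same filtration, and (6.2) holds for each of them. By Lemma 4.3, the limits of chains $i$ and $j$ agree on $[0,q_{ij}]$. For $q_{ij}<q<1$, the expected rate of their cross variation is at most
$$C\int e^{-|x_i^\rho-x_j^\rho-k|^2/4\rho^q}R_\rho(k)\,\mathrm dk,$$
which is bounded and tends to zero. So the two limits are orthogonal after $q_{ij}$.

Between consecutive values of the $q_{ij}$, the chains that have separated can therefore be represented with independent Brownian motions, on an enlarged space if necessary. Pathwise uniqueness for (2.2) determines the joint law. □

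## 7 Proofs: partial extinction

**Proof of Theorem 3.2.** (a) Suppose that $\sigma(y)\le\kappa y$ with $\kappa<1$. Apply Lemma 5.2 with $Q=\kappa^2y^2$ to solutions of (2.2). This gives $H(\theta,y)\le\kappa^2y^2/(1-\kappa^2)$. Hence $\Gamma$ is a stochastic exponential with bounded volatility, and never vanishes.

(b) **Step 1: Lower bound on $H$.** Choose $\kappa>1$ and $\ell\in I^\circ$ such that $g(y)\ge\kappa^2y^2$ on $[0,\ell]$. Put $c_\eta=\frac12(2-\eta)(1-\eta)$. Choose $\eta,\theta_1\in(0,1)$ with $c_\eta\kappa^2\theta_1\ge1$.

Let $\theta\in[\theta_1,1]$ and $0<y\le\ell/2$. Let $M$ solve (2.2) from $M(1-\theta)=y$, and put
$$X=M(1),\qquad \mu=\mathbb E[X^{2-\eta}],\qquad \mu_\ell=\mathbb E[X^{2-\eta};X>\ell].$$
Apply Itô's formula up to the hitting time of $0$, and use self-consistency. This gives
$$\mu-y^{2-\eta}=c_\eta\int_{1-\theta}^1\mathbb E\big[M(v)^{-\eta}g(X);X>0\big]\,\mathrm dv\ge c_\eta\kappa^2\int_{1-\theta}^1\mathbb E\big[M(v)^{-\eta}X^2;0<X\le\ell\big]\,\mathrm dv.$$
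On $\{X>0\}$, Young's inequality reads
$$X^{2-\eta}\le(1-\tfrac\eta2)M(v)^{-\eta}X^2+\tfrac\eta2M(v)^{2-\eta}.$$
Since $\mathbb E[M(v)^{2-\eta}]\le\mu$, the last integrand is at least $\mu-2\mu_\ell$. Using $1\le c_\eta\kappa^2\theta\le\kappa^2$, we get $\mu-y^{2-\eta}\ge\mu-2\kappa^2\mu_\ell$.

On $\{X>\ell\}$ we have $X^{2-\eta}\le4\ell^{-\eta}(X-y)^2$. The moment relation (5.1) therefore yields
$$y^{2-\eta}\le2\kappa^2\mu_\ell\le8\kappa^2\ell^{-\eta}H(\theta,y),$$
which is the claimed bound.

**Step 2: Absorption.** Put $q_1=1-\theta_1$. Start (2.2) from $y<\ell/2$ at a time $q\le q_1/2$, and let $\tau$ be the exit time of $(0,\ell/2)$. By Step 1, the drift of $\Gamma^\eta$ is at most $-c'<0$ up to time $\tau\wedge q_1$. Hence $\mathbb E[\tau\wedge q_1-q]\le y^\eta/c'$. The probability of exiting at $\ell/2$ is at most $2y/\ell$. So there is a $y_1\in(0,y_0)$ such that, from $y_1$, the process is absorbed at $0$ by time $q_1$ with probability at least $\frac12$.

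On compact subsets of $I^\circ$, the function $H$ is bounded above and away from zero. A Brownian time change shows that $\Gamma$, started from $y_0$, hits $y_1$ before time $q_1/2$ with positive probability. Therefore $\mathbb P(\Gamma(1)=0)>0$. This probability is below $1$ because $\mathbb E\Gamma(1)=y_0>0$. □

## 8 Proofs: extinction

Assume (Sup). Choose $\beta>1$ and $C_0$ such that $g(y)\ge\beta^2y^2-C_0$ on $[0,\infty)$. Choose $q_1\in(0,1)$ with $(1-q_1)\beta^2\ge1$. Fix $z=(t,x)$ and a large $K$.

Uniform second moment bounds are no longer available. We recover them by stopping, and then show that the moment relation forces the chain to vanish.

**Step 1: A window with bounded second moments.** The martingale $N^z$ is nonnegative and starts at or below $\|u_0\|_\infty$. So $\mathbb P(\sup N^z\ge K)\le C/K$. Its total quadratic variation is at most the time at which a Brownian motion from $N_0^z$ hits $0$. So $\mathbb P(\langle N^z\rangle_t\ge K)\le CK^{-1/2}$.

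For $r=\rho^q$ put
$$D(q)=\frac1r\int_{2r}^{4r}P_{h/2}\lambda^h_{t-h}(x)\,\mathrm dh.$$
By (4.1) and Fubini's theorem, $\int_{q_1/3}^{2q_1/3}D(q)\,\mathrm dq\le3\langle N^z\rangle_t$. Splitting according to whether $\langle N^z\rangle_t\le\sqrt K$, we find a deterministic $q_0=q_0(\rho)\in[q_1/3,2q_1/3]$ with $\mathbb P(D(q_0)\ge K)\le CK^{-1/4}$. From now on $r=\rho^{q_0}$.

Let $S$ be the first time $s\in[t-4r,t-2r]$ at which
$$N^z_s\ge K\qquad\text{or}\qquad\frac1r\int_{t-s}^{4r}P_{h/2}\lambda^h_{t-h}(x)\,\mathrm dh\ge K,$$
with $S=\infty$ if there is none. Then $S$ is a stopping time, and
$$\mathbb P(S<\infty)\le CK^{-1/4}. \tag{8.1}$$

Let $\mathbf z=(\mathbf t,\mathbf x)$ be uniform on $[t-3r,t-2r]\times\{w\colon|w-x|\le\sqrt r\}$. For $v\in[q_0,1]$, the density of $\mathbf z+\zeta_v$ at $(t-h,w)$ is at most
$$Cr^{-1}1_{\{2r\le h\le4r\}}\,p_{h/2}(w-x).$$
Moreover $\lambda^{\rho^v}\le\lambda^h$ for these $h$. Hence
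$$\mathbb E\big[\alpha^{\mathbf z}(v)1_{\{\mathbf t-\rho^v<S\}}\big]\le CK.$$
Similarly, $p_r(\mathbf x-\cdot)\le Cp_h(x-\cdot)$ for $h\in[3r,4r]$. So $M^{\mathbf z}(q_0)\le CN^z_{\mathbf t-r}\le CK$ on $\{\mathbf t-r<S\}$. It follows that the martingale
$$\tilde M(q)=1_{\{\mathbf t-r<S\}}\,N^{\mathbf z}_{(\mathbf t-\rho^q)\wedge S},\qquad q\in[q_0,1],$$
satisfies
$$0\le\tilde M(q_0)\le CK,\qquad\mathbb E(\tilde M(q)-\tilde M(q'))^2\le CK|q-q'|. \tag{8.2}$$
Extend $\tilde M$ as a constant to the left of $q_0$.

**Step 2: Passage to the limit.** Put $\Theta^{(s,w)}=1_{\{s<S\}}$. On $\{\Theta^{\mathbf z}=1\}$ we have $\tilde M=M^{\mathbf z}$ on $[q_0,1]$. By (8.2), every sequence $\rho\downarrow0$ has a subsequence along which $q_0\to q_*$, and $(\Theta^{\mathbf z},\tilde M)$ converges to some $(\Theta,M)$ in the sense of finite-dimensional distributions. The limit $M$ is nonnegative, bounded in $L^2$ and continuous in $L^2$.

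For $q>q_*$, the indicator $1_{\{\mathbf t-\rho^q<S\}}$ is known at scale $q$. It differs from $\Theta^{\mathbf z}$ with probability at most $\rho^q/r\to0$. This has two consequences. First, $M$ is a martingale in the filtration generated by $\Theta$ and $M$. Second, condition (i) of Lemma 4.4 holds. Condition (ii) follows from (8.2) and Doob's inequality.

Let $q_*<q<q'\le1$. Let $f\ge0$ be bounded and Lipschitz, and let $\varphi$ be convex with $\varphi''\in C_c(\mathbb R)$. We claim that
$$\mathbb E\big[\Theta f(M(q))\big(\varphi(M(q'))-\varphi(M(q))\big)\big]\ge\frac12\int_q^{q'}\mathbb E\big[\Theta f(M(q))\,\varphi''(M(v))\,g(M(1))\big]\,\mathrm dv. \tag{8.3}$$
Since $\varphi$ grows linearly, the left-hand side is the limit of
$$\mathbb E\big[1_{\{\mathbf t-\rho^q<S\}}f(\tilde M(q))\big(\varphi(\tilde M(q'))-\varphi(\tilde M(q))\big)\big].$$
By Itô's formula and (4.2), for any $A<\infty$ this is at least
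$$\frac12\int_q^{q'}\mathbb E\big[\Theta^{\mathbf z}f(M^{\mathbf z}(q))\,\varphi''(M^{\mathbf z}(v))\,\lambda^{\rho^v,A}(\mathbf z+\zeta_v)\big]\,\mathrm dv.$$
By (8.2), replacing $\varphi''(M^{\mathbf z}(v))$ by $\varphi''(M^{\mathbf z}(v-\delta))$ causes an error that vanishes as $\delta\downarrow0$, uniformly in $\rho$. After this replacement Lemma 4.4 applies. Letting $\rho\downarrow0$, then $\delta\downarrow0$, and finally $A\to\infty$, we obtain (8.3).

**Step 3: The limit is bounded.** In (8.3) take $q\le q_1$ and $q'=1$. Let $\varphi''\uparrow2$, with $\varphi(0)=\varphi'(0)=0$. Writing $f=f(M(q))$, we get a one-sided moment relation:
$$\mathbb E\big[\Theta f\,(M(1)^2-M(q)^2)\big]\ge(1-q)\,\mathbb E[\Theta f\,g(M(1))]\ge\mathbb E\big[\Theta f\,(M(1)^2-C_0)\big].$$
The term $\mathbb E[\Theta fM(1)^2]$ is finite and cancels. Since $f\ge0$ is arbitrary,
$$M(q)\le\sqrt{C_0}\quad\text{a.s. on }\{\Theta=1\},\qquad q\in[q_*,q_1]. \tag{8.4}$$
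The case $q=q_*$ follows by continuity in $L^2$.

**Step 4: The limit is zero.** Fix $\varepsilon>0$. There is a $c>0$ with $g(y)\ge c(y-\varepsilon)_+$ for all $y\geq0$. By Jensen's inequality,
$$\mathbb E[g(M(1))\mid\Theta,M(v)]\ge c\varepsilon\quad\text{on }\{M(v)\ge2\varepsilon\}.$$
For $n\in\mathbb N$ put
$$\varphi_n(y)=\sinh\big(n(y-2\varepsilon)_+\big)-n(y-2\varepsilon)_+.$$
Then $\varphi_n''$ is continuous, vanishes for $y\le2\varepsilon$, and satisfies $\varphi_n''\ge n^2\varphi_n$. By (8.4) we may modify $\varphi_n$ beyond $\sqrt{C_0}$ so that (8.3) applies on $[q_*,q_1]$.

With $f=1$, the continuous function $Y_n(q)=\mathbb E[\Theta\varphi_n(M(q))]$ therefore satisfies
$$Y_n(q')\ge Y_n(q_*)+\tfrac12c\varepsilon n^2\int_{q_*}^{q'}Y_n(v)\,\mathrm dv,\qquad q'\in[q_*,q_1].$$
By Gronwall's lemma and (8.4),
$$Y_n(q_*)\le\exp\big(n\sqrt{C_0}-\tfrac12c\varepsilon n^2(q_1-q_*)\big)\to0,\qquad n\to\infty.$$
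But $Y_n(q_*)$ is nondecreasing in $n$, so it is zero. Hence $M(q_*)\le2\varepsilon$ on $\{\Theta=1\}$. As $\varepsilon$ is arbitrary, $M(q_*)=0$ on $\{\Theta=1\}$.

**Step 5: Return to the fixed point.** The sequence $\rho\downarrow0$ in Step 2 was arbitrary. So Step 4, (8.1) and (8.2) show that, for every $\delta>0$,
$$\limsup_{\rho\downarrow0}\mathbb P(M^{\mathbf z}(q_0)>\delta)\le CK^{-1/4}.$$
Given $\varepsilon>0$, there is an $A<\infty$ such that
$$\int\big(p_h(x-w)-Ap_r(\mathbf x-w)\big)_+\,\mathrm dw\le\varepsilon\qquad\text{for all }h\in[3r,4r].$$
Thus $N^z_{\mathbf t-r}\le AM^{\mathbf z}(q_0)+Z$ with $Z\ge0$ and $\mathbb EZ\le\varepsilon\|u_0\|_\infty$. By Jensen's inequality,
$$\limsup_{\rho\downarrow0}\mathbb E[u(z)\wedge1]\le\limsup_{\rho\downarrow0}\mathbb E[N^z_{\mathbf t-r}\wedge1]\le CK^{-1/4}+\varepsilon\|u_0\|_\infty.$$
Let $\varepsilon\downarrow0$ and $K\to\infty$. This proves Theorem 3.3. □

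For concave $\sigma$, the ratio $\sigma(y)/y$ is nonincreasing. Corollary 3.4 therefore follows from Theorems 3.1–3.3.
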